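\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{Weak epsilon-nets of subexponential size in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\tOm}{\widetilde\Omega}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\maketitle

\begin{abstract}
A \emph{weak $\frac1r$-net} for a finite $X\subset\R^d$ is a set that meets
the convex hull of every $S\subseteq X$ with $|S|\ge|X|/r$. For constant $r$
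and growing $d$, Matou\v sek showed that $e^{\Omega(\sqrt d)}$ points can be
necessary, while the known general upper bounds are at least exponential
in~$d$. We prove that for every $r$ and all sufficiently large $d$, every
finite $X\subset\R^d$ has a weak $\frac1r$-net with at most $\exp(d^{1-c})$
points, where $c>0$ is an absolute constant. No assumption is made on the
point set.

The proof finds a single point lying deep in many of the sets $S$. It combines
a density increment, a barycenter whose weights come from a fixed-point
argument, and a central limit lemma for vectors observed through Gaussian noise.
\end{abstract}

\section{Introduction and statement of results}

\paragraph{\boldmath Weak $\eps$-nets.}
Given a finite $X\subset\R^d$ and $\eps\in(0,1]$, a \emph{weak $\eps$-net} for
$X$ is a set $N\subset\R^d$ having a point in $\conv(S)$ for each
$S\subseteq X$ with $|S|\ge\eps|X|$. The notion goes back to Haussler and
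Welzl \cite{HW}. It is the tool that turns fractional transversals of convex
sets into actual ones, as in the $(p,q)$-theorem of Alon and Kleitman
\cite{AK}. We write $\eps=\frac1r$, and we let $f(d,r)$ be the least number such
that every finite $X\subset\R^d$ has a weak $\frac1r$-net of that size. Alon,
B\'ar\'any, F\"uredi, and Kleitman \cite{ABFK} proved that $f(d,r)$ is finite.

For fixed $d$ and growing $r$, the bound $O(r^d\operatorname{polylog}r)$ of
Chazelle et al.\ \cite{CEGGSW} (see also \cite{MW}) was improved by Rubin
\cite{R2,Rd}, whose exponents are about $d-\frac12$. The first superlinear
lower bound, $\Omega(r\log^{d-1}r)$, is due to Bukh, Matou\v sek, and Nivasch
\cite{BMN}. Bhore, Browne, and Zheng \cite{BBZ} recently raised it to
$r^{\sqrt{d/2}-O(1)}$ for $d\ge3$.

For fixed $r$ and growing $d$, Matou\v sek \cite{M} proved
$f(d,50)=\Omega(e^{\sqrt{d/2}})$, and all the upper bounds just mentioned are
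at least exponential in $d$. Thus both regimes leave the same gap for
$\log f(d,r)$, between $\sqrt d$ and $d$. We show that in the second regime
the growth is not linear.

\begin{theorem}\label{t:main}
Let $c=1/3000$. For every $r\ge1$ there is $d_0$ such that
\[
 f(d,r)\le\exp\bigl(d^{1-c}\bigr)\qquad\text{for all } d\ge d_0 .
\]
\end{theorem}

The proof also covers multisets. Consequently, for $d\ge d_0$, a finite family
of convex sets in $\R^d$ with fractional transversal number at most $r$ can be
pierced by $\exp(d^{1-c})$ points. We have not optimized $c$. The theorem does
not reach Matou\v sek's lower bound, and it says nothing new for fixed $d$ and
$r\to\infty$.

\paragraph{A common deep point.}
Call $q\in\R^d$ \emph{$\eta$-deep} in $S\subseteq X$ if every closed halfspace
containing $q$ contains at least $\eta|X|$ points of $S$. In
Section~\ref{s:nets} we derive Theorem~\ref{t:main} from the following
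statement.

\begin{prop}\label{p:deep}
Let $r$ be fixed, let $d$ be sufficiently large, and put
$\eta:=\exp(-d^{1-1/2600})$. Let $X\subset\R^d$ be a finite set of at least
$e^d$ points in general position, and let $\nu$ be a probability distribution
on the sets $S\subseteq X$ with $|S|\ge|X|/r$. Then some point is $\eta$-deep
in $S$ with $\nu$-probability at least $\eta$.
\end{prop}

To prove it, we pass in Section~\ref{s:spread} to a part of $X$ and a
subfamily that are \emph{spread}: further restrictions can raise the density of
the sets only very slowly. In Section~\ref{s:center} we remove a small part of
$X$ and let $q$ be a weighted barycenter of the rest.

If $q$ is not deep in $S$, there is an affine function $u$ that is nonpositive
at $q$ and positive on nearly all of $S$. There are two possibilities. If rare
and large values carry a noticeable share of the negative part of $u$, then
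their location can be guessed cheaply. This contradicts an extremal choice made
in defining $q$ (Section~\ref{s:heavy}). Otherwise $u$ turns out to be almost
zero on $S$, although it is not small on $X$. We exclude this in
Section~\ref{s:light} by anticoncentration.

\paragraph{A central limit lemma.}
The anticoncentration comes from the next lemma. Let $z$ be a bounded random
vector, of which we observe a very noisy copy, and let $v$ be an independent
random direction that is not too predictable. The lemma says that the
conditional law of $\ip{v,z}$ has a nearly quadratic log-Laplace transform.

\begin{lemma}\label{l:clt}
Let $D\ge2$, and let $z\in\R^D$ be a random vector with finitely many values
and $|z|^2\le4D$. Let $v\in\R^D$ be a symmetric random vector with
$|v|\le2\rho$ and $\E e^{\ip{v,w}}\le e^{2\sigma^2|w|^2}$ for all $w\in\R^D$.
Let $0<\tau\le T$, let $t$ be uniform in $[\tau,T+\tau]$, and let $\xi$ be a
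standard Gaussian vector, with $z,v,t,\xi$ independent. Put
\[
 W:=tz+\sqrt t\,\xi,\qquad
 \psi(s):=\ln\E\bigl[e^{s\ip{v,z}}\bigm|v,t,W\bigr].
\]
If $s^2\sigma\rho\le\tau$, then for an absolute constant $C$,
\[
 \E\,|\psi''(s)-\psi''(0)|\le
 C\sigma^2D\sqrt{\frac{\tau\ln D}{T}}
 +C\sqrt{\frac DT}\cdot\frac{s^2\sigma^2\rho^2}{\tau}.
\]
\end{lemma}

The proof, in Section~\ref{s:clt}, is independent of the rest of the paper.

\paragraph{Sources of the methods.}
Subexponential bounds of a related kind are known for all-zero submatrices of
low-rank matrices; see Lovett \cite{L} and Hunter, Milojevi\'c, Sudakov, and
Tomon \cite{HMST}. Those results assume integer or otherwise controlled
entries, whereas our point sets may have arbitrarily many scales.

We take spreadness from Kelley, Lovett, and Meka \cite{KLM}, and the
normalization of the points from Forster \cite{F}. The weights in
Section~\ref{s:center} are modeled on Lewis weights (see \cite{CP}).
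Section~\ref{s:heavy} uses Maurey's sampling argument \cite{P}, followed by a
Gaussian shift as in the covering estimates of Bourgain, Lindenstrauss, and
Milman \cite{BLM}. The observation process in Lemma~\ref{l:clt} is Eldan's
stochastic localization \cite{E,EM}, and stopping it at a random time is the
idea of correlation rounding \cite{RT}.

\section{From deep points to nets}\label{s:nets}

We use two known results. The $\eps$-net theorem \cite{HW} states that a set
system of VC-dimension $k$, with any probability measure on its finite ground
set, has an $\eps$-net of size $O(\frac k\eps\log\frac k\eps)$. Kupavskii
\cite{K} showed that polytopes with $m$ vertices in $\R^d$ have VC-dimension
$O(d^2m\log m)$.

\begin{proof}[Proof of Theorem~\ref{t:main}]
First let $X$ be as in Proposition~\ref{p:deep}. For $S\subseteq X$ with
$|S|\ge|X|/r$, let $K_S$ be the set of points that are $\eta$-deep in $S$.
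There are finitely many such $S$. By the proposition and the minimax theorem,
some finitely supported probability measure gives mass at least $\eta$ to
every $K_S$.

Each $S$ has a subset $S^*$ of size $O(\frac d\eta\log\frac d\eta)$ meeting
every closed halfspace that contains at least $\eta|X|$ points of $S$. By
separation, $K_S\subseteq\conv(S^*)$. Hence an $\eta$-net for polytopes with
that many vertices, taken with respect to the above measure, is a weak
$\frac1r$-net for $X$. For large $d$ its size is at most
$\eta^{-3}\le\exp(d^{1-c})$.

For an arbitrary finite multiset, replace each point by the same large number
of copies and perturb them into general position. We may take the resulting
nets inside the convex hull. As the perturbation tends to zero, a subsequence
of the nets converges, and the limit is a net for $X$.
\end{proof}

\section{Spread families}\label{s:spread}

From now on $r$ is fixed and $d$ is large. We put
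\[
 D:=d+1,\qquad \delta:=D^{-1/1250},\qquad \lambda:=\delta^{-1/2}/D .
\]
Asymptotic notation refers to $D\to\infty$. It is uniform in $X$ and $\nu$, and
its constants may depend on $r$. The symbols $\tO$ and $\tOm$ also hide powers
of $\ln D$. For matrices, $\ip{\cdot,\cdot}$ and $\|\cdot\|$ are the Frobenius
inner product and norm, and $\|\cdot\|_1$ is the trace norm. Mutual information
is denoted by $I(\cdot\,;\cdot)$.

Let $X$ and $\nu$ be as in Proposition~\ref{p:deep}. For a nonempty
$X'\subseteq X$ and a family $\B'$ of positive probability, let $\gamma$ be the
expectation of $|S\cap X'|/|X'|$ given $S\in\B'$. Choose $X'$ and $\B'$ to
maximize
\[
 \gamma\cdot\bigl(\nu(\B')\,|X'|/|X|\bigr)^{\lambda}.
\]
The maximum is at least $1/r$. So $\gamma\ge1/r$, and both $\nu(\B')$ and
$|X'|/|X|$ are at least $r^{-1/\lambda}=\exp(-O(D^{1-1/2500}))$.

We now rename $X'$ as $X$, let $\mu$ be the uniform probability measure on it,
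and condition $\nu$ on $\B'$. The sets of positive probability are called
\emph{members}. We regard them as an indexed family of subsets of the new $X$.
Proposition~\ref{p:deep} follows once we prove the following.

\begin{prop}\label{p:reduced}
There is a point $q$ such that, with $\nu$-probability at least
$\exp(-\delta^{-68})$, every closed halfspace containing $q$ meets $S$ in a set
of $\mu$-measure more than $D^{-20}$.
\end{prop}

Put $f_S:=1_S/\gamma\le r$. For a nonempty family $\B$ of members, put
\[
 g_\B:=\E[f_S\mid S\in\B],\qquad \cost(\B):=\ln\bigl(1/\nu(\B)\bigr).
\]
For $w\colon X\to[0,1]$ write $\mu(w):=\int w\,d\mu$. Then
\begin{equation}\label{e:spread}
 \int w\,g_\B\,d\mu\le\mu(w)^{1-\lambda}\,\nu(\B)^{-\lambda}.
\end{equation}
For indicator functions this is the maximality of our choice. The general case
follows by averaging over the level sets of $w$ and using concavity.

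\begin{lemma}\label{l:reg}
Let $w\colon X\to[0,1]$ be nonzero.
\begin{enumerate}
\item[\rm(i)] Every member satisfies $\int f_S\,d\mu\ge1-\lambda$.
\item[\rm(ii)] For $s>0$, the members with $\int wf_S\,d\mu>(1+s)\mu(w)$ have
probability at most $\mu(w)^{-1}(1+s)^{-1/\lambda}$.
\item[\rm(iii)] If $\eps_\B:=2\lambda(\cost(\B)+11\ln D)\le1$, then
$\int wg_\B\,d\mu\le(1+\eps_\B)\mu(w)+D^{-10}$.
\item[\rm(iv)] Let $S$ have law $\nu$ conditioned on $\B$. Let $\pi'$ be a
random measure on $X$ of total mass at most $1$, possibly dependent on $S$, and
put $K:=\ln\max\{D,\max_X d\pi'/d\mu\}$. Then
\[
 \E\Bigl(\int(f_S-1)\,d\pi'\Bigr)_+\le
 4r\lambda\bigl(\E K+I(S;\pi')+\cost(\B)+1\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that the members violating (i) have probability $\beta>0$. Then
\eqref{e:spread}, applied to the other members, gives
$1<(1-\lambda)\beta+(1-\beta)^{1-\lambda}\le1$, which is absurd. Part (ii) is
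\eqref{e:spread} for the family of members in question. Part (iii) is trivial
if $\mu(w)\le D^{-11}$, and otherwise it follows from \eqref{e:spread}.

For (iv), put $Y:=(\int(f_S-1)\,d\pi')_+\le r$ and
$\varphi:=Y/(4r\lambda)-K$. First fix $\pi'$ and draw $S$ from $\nu$. If the
mass of $\pi'$ is below $1/D$, then $\varphi\le0$. Otherwise (ii), with
$w=e^{-K}d\pi'/d\mu$, gives
\[
 \Pr[Y>s]\le\exp\bigl(2K-s/(2r\lambda)\bigr).
\]
In either case $\E e^\varphi\le2$. Now use the entropy inequality
$\E_P\varphi\le\mathrm{KL}(P\|P_0)+\ln\E_{P_0}e^\varphi$, where $P$ is the
joint law of $(S,\pi')$ and $P_0$ is the product of $\nu$ with the law of
$\pi'$. Here $\mathrm{KL}(P\|P_0)=I(S;\pi')+\cost(\B)$.
\end{proof}

Next we pass to homogeneous coordinates, replacing each point $x$ by
$(x,1)\in\R^D$. Any $D$ of these vectors are linearly independent, and there
are more than $4D$ of them. By Forster's theorem \cite{F}, under these
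conditions we can apply an invertible linear map and multiply each vector by a
positive number so that
\[
 |x|^2=D\quad\text{for all }x\in X,\qquad \int xx^\T d\mu=\Id .
\]
Positive combinations of these vectors represent points of the original convex
hull, and closed halfspaces are given by linear inequalities. We write
\[
 F_S:=\int f_S\,xx^\T d\mu,\qquad
 \Sigma_R:=\int_R xx^\T d\mu\quad\text{for }R\subseteq X .
\]

\begin{lemma}\label{l:moments}
The family $\B_0$ of members with $\|F_S-\Id\|^2\le\delta^{-2/3}$ has
probability at least $\frac12$.
\end{lemma}

\begin{proof}
For $x'\in X$ let $b(x')$ be the probability that $x'\in S$, so that
$\int b\,d\mu=\gamma$. The function $w(x):=\ip{x,x'}^2/D^2$ takes values in
$[0,1]$, and $\mu(w)=1/D$. Apply \eqref{e:spread} to $w$ and to the members
containing $x'$, and integrate over $x'$:
\[
 \E\|F_S\|^2=\E\iint f_S(x)f_S(x')\ip{x,x'}^2\,d\mu\,d\mu
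 \le\frac{D^{1+\lambda}}\gamma\int b^{1-\lambda}d\mu\le D(Dr)^\lambda .
\]
Since $\E\tr F_S=D$, we get
$\E\|F_S-\Id\|^2\le D((Dr)^\lambda-1)=\tO(\delta^{-1/2})$. Markov's inequality
finishes the proof.
\end{proof}

\section{The choice of the point}\label{s:center}

We use the further parameters
\[
 \kappa:=\delta^7,\qquad \zeta:=\delta^{45},\qquad \theta_0:=\delta^{-47},
 \qquad H:=\delta^4D,\qquad L:=\delta^{20}D .
\]

\subsection{An extremal subfamily}

Call $R\subseteq X$ \emph{clustered} if $\|\Sigma_R\|^2\ge\zeta D\mu(R)$. Note
that $D\mu(R)=\tr\Sigma_R$. A disjoint union of clustered sets is clustered,
since positive semidefinite matrices have nonnegative inner products.

A pair $(\B,Q)$ with $\B\subseteq\B_0$ and $Q\subseteq X$ is \emph{admissible}
if $\cost(\B)\le\delta^{46}D$, the set $Q$ is clustered, and
$\mu(S\cap Q)\le D^{-5}\mu(Q)$ for all $S\in\B$. Its \emph{value} is
\[
 \frac{\Phi(\B)}{10\lambda}+\delta^{-21}D\mu(Q)-\cost(\B),
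 \qquad\text{where }\ \Phi(\B):=\int(1-\kappa-g_\B)_+\,d\mu .
\]
We fix an admissible pair $(\B,Q)$ of maximum value. Comparison with
$(\B_0,\emptyset)$ shows that this value is at least $-\ln2$. Put
\[
 E:=\{x:g_\B(x)<1-\kappa\},\qquad A:=X\setminus(E\cup Q).
\]

\begin{lemma}\label{l:state}
We have $\cost(\B)\le2\delta^{-67}$ and $\mu(X\setminus A)\le\delta^{-75}/D$.
Moreover, $\Sigma_A$ has at most $\delta^{-15}$ eigenvalues below $\frac12$.
\end{lemma}

\begin{proof}
Admissibility gives $\eps_\B\le\zeta/4$. The matrix
$F:=\int g_\B\,xx^\T d\mu$ satisfies $\|F-\Id\|\le\delta^{-1/3}$, by convexity.

Suppose that $Q\ne\emptyset$, and put $Y:=\Sigma_Q$. Then
$(\tr Y)^2\ge\|Y\|^2\ge\zeta\tr Y$, so $\|Y\|\ge\zeta$. The integral of
$x^\T Yx$ over $X\setminus Q$ equals $\tr Y-\|Y\|^2$. We apply
Lemma~\ref{l:reg}(iii) to $x^\T Yx/D$ on $X\setminus Q$, and we use that the
members almost avoid $Q$. This gives
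\[
 \ip{Y,F-\Id}\le-\|Y\|^2+\eps_\B\tr Y+D^{-3}\le-\tfrac12\|Y\|^2 .
\]
Hence $\|Y\|\le2\delta^{-1/3}$, and $D\mu(Q)\le\|Y\|^2/\zeta\le\delta^{-46}$.

By Lemma~\ref{l:reg}(i) and (iii),
\[
 \Phi(\B)\le\int(1-g_\B)_+\,d\mu\le\int(g_\B-1)_+\,d\mu+\lambda
 \le\eps_\B+2\lambda .
\]
Since the value is at least $-\ln2$, we obtain
$\cost(\B)\le\frac15\cost(\B)+4\ln D+\delta^{-67}$. This proves the first
claim. The second follows from $\mu(E)\le(\eps_\B+2\lambda)/\kappa$ and the
bound on $\mu(Q)$.

Finally, let $\Pi$ be the orthogonal projection onto the eigenvectors of
$\Sigma_A$ with eigenvalues below $\frac12$, and suppose that its rank is
$n\ge1$. The integral of $|\Pi x|^2$ over $X\setminus A$ is at least $n/2$.
Treating $A$, $E$, and $Q$ separately, we get
\[
 \ip{\Pi,F-\Id}\le\eps_\B n-\kappa n/2+D^{-3}\le-\kappa n/4 .
\]
Therefore $\kappa n/4\le\sqrt n\,\delta^{-1/3}$, and $n\le\delta^{-15}$.
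\end{proof}

\subsection{Weights}

In the few directions where $\Sigma_A$ is small, $A$ may be arbitrarily thin.
We stretch these directions and shrink the vectors that become too long. The
shrinking must not create new thin directions, and for this reason we also
change the measure.

\begin{lemma}\label{l:weights}
There are a probability measure $\pi$ on $A$ and vectors $z=z(x)$, $x\in A$,
with the following properties. They are positive multiples of the images of the
vectors $x$ under one invertible linear map, and
\begin{enumerate}
\item[\rm(i)] $\int zz^\T d\pi=\Id$ and $|z|^2\le4D$;
\item[\rm(ii)] $\frac12\mu\le\pi\le\delta^{-20}\mu$ on $A$, and
$\sum_{x\in X}|\pi(x)-\mu(x)|\le\delta^{-76}/D$;
\item[\rm(iii)] if $R\subseteq A$ is not clustered, then
$\|\int_R zz^\T d\pi\|^2\le24H\pi(R)$, and every $R_1\subseteq R$ satisfies
\[
 \pi(R_1)\le2\mu(R_1)+2\delta^3\sqrt{\mu(R)/D}.
\]
\end{enumerate}
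\end{lemma}

\begin{proof}
Let $V$ be spanned by the eigenvectors of $\Sigma_A$ with eigenvalues at least
$\frac12$. Its codimension $n$ is at most $\delta^{-15}$. Let $\omega_0>0$ be
very small. For $\omega\in[\omega_0,1]^A$ define
\[
 N:=\int_A(1-\omega)xx^\T d\mu,\qquad p(x):=1+\frac{x^\T Nx}L,\qquad
 G:=\int_A p\,\omega\,xx^\T d\mu .
\]
The matrix $G$ is positive definite. Let $G_V$ be its compression to $V$, let
$x_V$ be the orthogonal projection of $x$ to $V$, and put
\[
 \ell(x):=x^\T G^{-1}x-x_V^\T G_V^{-1}x_V .
\]
This is the squared distance of $G^{-1/2}x$ from the subspace $G^{1/2}V$, and
$\int_A p\,\omega\,\ell\,d\mu=n$.

By Brouwer's theorem the map
$\omega\mapsto\max\{\omega_0,H/\max(H,\ell)\}$ has a fixed point, which we now
consider. Wherever $\omega<1$ we have $\omega\ell\ge H$. Thus
\begin{equation}\label{e:budget}
 \mu\{\omega<1\}+\|N\|^2/L\le\int_{\{\omega<1\}}p\,d\mu\le n/H .
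\end{equation}
In particular $\omega=1$ on at least half of $X$. By general position, the
smallest eigenvalue of $G$ is bounded below independently of $\omega_0$, and so
$\ell$ is bounded above independently of $\omega_0$. For small enough
$\omega_0$ we therefore have $\omega\ell\le H$ everywhere.

From \eqref{e:budget} we get $\|N\|\le\sqrt\delta$ and $\tr N\le\delta^{-19}$.
Hence
\[
 1\le p\le1+\delta^{-39/2},\qquad
 \int_A(p-1)\,d\mu\le\frac{\tr N}L\le\frac{\delta^{-39}}D,\qquad
 G_V\succeq(\Sigma_A-N)_V\succeq\tfrac25\Id .
\]
Put $Z:=\int_Ap\,d\mu=1+O(\delta^{-75}/D)$, and define
\[
 \pi:=Z^{-1}p\,1_A\,\mu,\qquad z:=\sqrt{Z\omega}\;G^{-1/2}x .
\]
Then (ii) holds and $\int zz^\T d\pi=\Id$. Write $z=z_1+z_2$, where $z_1$ is
the orthogonal projection of $z$ to $G^{1/2}V$. We have
$z_1=\sqrt{Z\omega}\,Jx$ for the linear map $Jx:=G^{1/2}G_V^{-1}x_V$, whose
squared operator norm is at most $\frac52$. Also
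$|z_2|^2=Z\omega\ell\le2H$. This proves (i).

Now let $R$ be not clustered. Since
$\int_Rz_1z_1^\T d\pi\preceq\delta^{-20}J\Sigma_RJ^\T$, the squared norm of
this integral is at most $7\delta^{-40}\zeta D\mu(R)\le H\pi(R)$. The matrix
$\int_Rz_2z_2^\T d\pi$ is at most $\Id$ and has trace at most $2H\pi(R)$, so
its squared norm is at most $2H\pi(R)$. As
$zz^\T\preceq2z_1z_1^\T+2z_2z_2^\T$, the first bound in (iii) follows. For the
second,
\[
 Z\pi(R_1)=\mu(R_1)+\ip{N,\Sigma_{R_1}}/L
 \le\mu(R_1)+\sqrt\delta\,\sqrt{\zeta D\mu(R)}\,/L . \qedhere
\]
\end{proof}

\subsection{Separating functions}

\emph{We let $q$ be the point represented by the vector $\int z\,d\pi$.}

Let $\B_1$ consist of the members $S\in\B$ with
$\int_E(1-\kappa-f_S)\,d\mu\ge\Phi(\B)-D^{-2}$. This integral is at most $1$,
and its mean over $\B$ is $\Phi(\B)\ge0$. Hence
$\nu(\B_1)\ge\nu(\B)/(2D^2)$. The purpose of $\B_1$ is the following
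observation. Suppose that $\B'\subseteq\B_1$ is nonempty, that
$R'\subseteq A$, and that $\int_{R'}(1-\kappa-f_S)\,d\mu\ge a$ for all
$S\in\B'$. Then
\begin{equation}\label{e:keep}
 \Phi(\B')\ge\int_{E\cup R'}(1-\kappa-g_{\B'})\,d\mu\ge\Phi(\B)+a-D^{-2}.
\end{equation}

Call $S\in\B_1$ \emph{bad} if some closed halfspace containing $q$ meets $S$ in
a set of $\mu$-measure at most $D^{-20}$. For each bad $S$ we fix a vector
$y=y_S$ such that the function $u:=\ip{y,z}$ on $A$ satisfies
\begin{equation}\label{e:sep}
 \int|u|\,d\pi=1,\qquad\int u\,d\pi\le0,\qquad
 \mu\{x\in S\cap A:u(x)\le0\}\le D^{-20}.
\end{equation}
By Lemma~\ref{l:weights}(i),
\[
 y=\int uz\,d\pi,\qquad |y|\le2\sqrt D,\qquad |u|\le4D .
\]
Write $u_-:=\max(-u,0)$, so that $\int u_-\,d\pi\ge\frac12$. We call a bad
member \emph{heavy-tailed} if $\int(u_--\theta_0)_+\,d\pi>1/\ln D$, and
\emph{light-tailed} otherwise.

\begin{lemma}\label{l:heavy}
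The heavy-tailed members have probability less than $\nu(\B_1)/4$.
\end{lemma}

\begin{lemma}\label{l:light}
The light-tailed members have probability less than $\nu(\B_1)/4$.
\end{lemma}

By these two lemmas, the members of $\B_1$ that are not bad have probability at
least $\nu(\B_1)/2\ge\exp(-\delta^{-68})$. This proves
Proposition~\ref{p:reduced}. The lemmas are proved in the next two sections.

\section{Heavy tails}\label{s:heavy}

\subsection{Guessing}

We say that an object suitable for $S$ can be \emph{guessed at cost $k$} if
there is a random object, with a law that does not depend on $S$, which is
suitable with probability at least $e^{-k}$. Suppose that this holds, with one
law, for all members of some family. Then some list of $\lceil e^k\rceil$
objects contains a suitable one for at least half of that family, as measured
by $\nu$. Indeed, a list of independent samples achieves this on average.

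Our basic guess is a \emph{Maurey average}
\[
 \hat y:=\frac1k\sum_{i=1}^k\sgn\bigl(u(x_i)\bigr)\,z(x_i),
\]
where $x_1,\dots,x_k$ are independent with law $|u|\pi$. Its mean is $y$, and
$\E|\hat y-y|^2\le4D/k$. Thus
\begin{equation}\label{e:maurey}
 \Pr\bigl[\,|\hat y-y|^2\le8D/k\,\bigr]\ge\tfrac12 .
\end{equation}
The law of $\hat y$ is at most $(8D)^k$ times the law obtained by drawing the
$x_i$ from $\pi$ and the signs uniformly. The latter does not depend on $S$.

\begin{lemma}\label{l:fine}
Let $\theta_0\le\theta\le4D$. For a bad member we can guess, at cost
$\tO(D/\theta)$, a set $R\subseteq A$ such that, outside a set of
$\pi$-measure at most $D^{-20}$,
\[
 \{u\le-\theta\}\subseteq R\subseteq\{u\le-\theta/2\}.
\]
\end{lemma}

\begin{proof}
Take $k:=\lceil D/\theta\rceil$ and guess $\hat y$ such that $e:=y-\hat y$
satisfies $|e|^2\le8\theta$. Let $\xi$ be an independent standard Gaussian
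vector, and put $\sigma:=\theta/(\sqrt D\ln D)$. Let $K$ be the set of vectors
$w$ with $\pi\{|\ip{w,z}|>\theta/4\}\le D^{-20}$. By the Gaussian tail bound
and Markov's inequality, $\Pr[\sigma\xi\in K]\ge\frac12$. Since $K=-K$,
\[
 \Pr[\sigma\xi\in e+K]\ge e^{-|e|^2/(2\sigma^2)}\Pr[\sigma\xi\in K]
 \ge\exp\bigl(-\tO(D/\theta)\bigr).
\]
On this event the set
$R:=\{x\in A:\ip{\hat y+\sigma\xi,z}\le-3\theta/4\}$ is suitable.
\end{proof}

For a heavy-tailed member we have
$\int_{\theta_0}^{4D}\pi\{u\le-s\}\,ds>1/\ln D$. So there is
$\theta=2^j\theta_0\le4D$, with $j\ge0$ an integer, such that
$\theta\,\pi\{u\le-\theta\}\ge\ln^{-3}D$. We call it the \emph{scale} of the
member. A set $R$ as in Lemma~\ref{l:fine}, for this $\theta$, satisfies
\begin{equation}\label{e:R}
 \frac1{2\theta\ln^3D}\le m:=\pi(R)\le\frac3\theta,\qquad
 \mu(R\cap S)\le3D^{-20}.
\end{equation}

If $R$ is not clustered, then a rough approximation of it can be guessed much
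more cheaply than $R$ itself.

\begin{lemma}\label{l:coarse}
Let $S$ be heavy-tailed with scale $\theta$, and suppose that a set $R$ as above
is not clustered. Then one of the two numbers
\[
 a=\frac1{\theta\ln^{10}D},\qquad a=\frac\delta{\theta\ln^{10}D}
\]
satisfies $\delta aD=\tOm(1)$ and has the following property. At cost
$\tO(\delta aD)$ we can guess a set $R'\subseteq A$ with
\[
 \pi(R'\cap R)\ge a+\delta^{13/2}\pi(R').
\]
The law of the guess depends only on $\theta$ and $a$.
\end{lemma}

\begin{proof}
We distinguish two cases, according to whether there are a vector $e$ and a set
$R_1\subseteq R$ with
\begin{equation}\label{e:case}
 |e|^2\le8\theta/\delta,\qquad \ip{e,z}\le-\theta/4\ \text{ on }R_1,\qquad
 m_1:=\pi(R_1)\ge m/3 .
\end{equation}

\emph{Case 1: there are no such $e$ and $R_1$.} Then $\theta\le\delta D$, for
otherwise $e=y$ would do. Guess a Maurey average with
$k:=\lceil\delta D/\theta\rceil$ and $|y-\hat y|^2\le8\theta/\delta$, and put
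$R':=\{\ip{\hat y,z}\le-\theta/4\}$. Since \eqref{e:case} fails for
$e=y-\hat y$, we have $\pi(R'\cap R)\ge m/3$. On the other hand,
\[
 \pi(R')\le\pi\{|u|\ge\theta/8\}+\pi\{|\ip{e,z}|\ge\theta/8\}
 =O\bigl(1/(\delta\theta)\bigr).
\]
So the first value of $a$ works.

\emph{Case 2: \eqref{e:case} holds.} Put
\[
 b:=\int_{R_1}z\,d\pi,\qquad \Gamma:=\int_{R_1}zz^\T d\pi\preceq\Id,\qquad
 \beta:=|b|^2/m_1 .
\]
From $|\ip{e,b}|\ge m_1\theta/4$ we get
$\beta\ge m_1\theta\delta/128=\Omega(\delta/\ln^3D)$. By the Cauchy--Schwarz
inequality, $\beta$ is at most the largest eigenvalue of $\Gamma$. Hence
$\beta\le1$, and by Lemma~\ref{l:weights}(iii),
\[
 \beta^2\le\|\Gamma\|^2\le24Hm\le72\,\delta^4D/\theta .
\]
In particular $D/\theta=\tOm(\delta^{-2})$. So the second value of $a$
satisfies $\delta aD=\tOm(1)$.

Let $k:=\lceil\delta^3D/\theta\rceil$, so that $\|\Gamma\|^2\le72\delta k$. Let
$\bar z$ be the average of $z(x_1),\dots,z(x_k)$, where the $x_i$ are
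independent with law $\pi$ conditioned on $R_1$. Put
\[
 R':=\{x\in A:\ip{\bar z,z(x)}\ge\delta\theta/256\}.
\]
For one more independent sample $x$ from $R_1$, the variable
$Y:=\ip{\bar z,z(x)}$ satisfies
\[
 \E Y=\frac\beta{m_1}\ge\frac{\delta\theta}{128},\qquad
 \E Y^2\le\frac{b^\T\Gamma b}{m_1^3}+\frac{\|\Gamma\|^2}{km_1^2}
 \le\frac{\beta+72\delta}{m_1^2}.
\]
The Paley--Zygmund inequality gives
\[
 \E\,\pi(R'\cap R_1)\ge\frac{m_1\beta^2}{4(\beta+72\delta)}
 =\Omega\Bigl(\frac\delta{\theta\ln^9D}\Bigr).
\]
Further, $\E|\bar z|^2\le\beta/m_1+4D/k=O(\delta^{-3}\theta)$, and so
$\E\,\pi(R')=O(\delta^{-5}/\theta)$ by Chebyshev's inequality.

Thus $\pi(R'\cap R)-\delta^{13/2}\pi(R')$ has expectation at least $2a$. It
never exceeds $3/\theta$, so it is at least $a$ with probability at least
$1/D$. Drawing the $x_i$ from $\pi$ instead decreases this probability by a
factor of at most $m_1^{-k}\le D^{2k}$. The total cost is
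$\tO(k)=\tO(\delta aD)$.
\end{proof}

\subsection{Proof of Lemma~\ref{l:heavy}}

Suppose that the lemma fails. We construct an admissible pair of larger value
than $(\B,Q)$.

Pass to the heavy-tailed members with the most popular scale $\theta$. By
Lemma~\ref{l:fine} there is a list $\mathcal R$ of sets, with
$\ln|\mathcal R|=\tO(D/\theta)$, that contains a suitable $R$ for half of these
members. Assign such an $R$ to each of them. So far the cost of our family
exceeds $\cost(\B)$ by $\tO(1)$. Every family constructed below has cost at
most $2\delta^{-67}+\tO(D/\theta_0)\le\delta^{46}D$, as admissibility requires.

\emph{Suppose first that at least half of the remaining members have a
clustered $R$.} Let $\B'$ consist of those with the most popular clustered $R$.
This set is disjoint from $Q$, and $\mu(R)\ge\delta^{20}m\ge D^{-2}$. So
$(\B',Q\cup R)$ is admissible by \eqref{e:R}. By \eqref{e:keep} with
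$R'=\emptyset$, the value increases by at least
\[
 \delta^{-21}D\mu(R)-\tO(D/\theta)\ge
 \tOm(\delta^{-1}D/\theta)-\tO(D/\theta)>0 .
\]

\emph{Otherwise at least half of them have an $R$ that is not clustered.} Keep
those with the more popular value of $a$ in Lemma~\ref{l:coarse}. Take a list
$\mathcal R'$, with $\ln|\mathcal R'|=\tO(\delta aD)$, that contains a suitable
$R'$ for half of them, and assign such an $R'$ to each member served.

Discard every member for which some pair
$(R,R')\in\mathcal R\times\mathcal R'$ violates
\begin{equation}\label{e:nocomp}
 \int_{R'\setminus R}f_S\,d\mu\le(1+\kappa)\mu(R'\setminus R)+D^{-10}.
\end{equation}
A violation requires $\mu(R'\setminus R)\ge D^{-11}$. By
Lemma~\ref{l:reg}(ii), the discarded members have probability at most
\[
 |\mathcal R|\,|\mathcal R'|\,D^{11}(1+\kappa)^{-1/\lambda}\le\exp(-\delta^8D).
\]
This is negligible, since our family has probability at least
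$\exp(-3\delta^{-67})$.

Consider a surviving member and its assigned sets. We have
$\mu(R)\le6/\theta$ and $\theta\le4D$, so Lemma~\ref{l:weights} gives
\[
 2\mu(R'\cap R)\ge\pi(R'\cap R)-10\delta^3/\theta
 \ge\tfrac12a+\tfrac12\delta^{13/2}\mu(R').
\]
Together with \eqref{e:R} and \eqref{e:nocomp}, this yields
\[
 \int_{R'}(1-\kappa-f_S)\,d\mu\ge\mu(R'\cap R)-2\kappa\mu(R')-D^{-9}\ge a/5 .
\]
Let $\B'$ consist of the survivors with the most popular $R'$. We do not fix
$R$, so $\cost(\B')\le\cost(\B)+\tO(\delta aD)$. The pair $(\B',Q)$ is
admissible. By \eqref{e:keep}, the value increases by at least
\[
 \frac{a/5-D^{-2}}{10\lambda}-\tO(\delta aD)
 =\Omega\bigl(\sqrt\delta\,aD\bigr)-\tO(\delta aD)>0 .
\]
Both cases contradict the maximality of $(\B,Q)$. \qed

\section{Light tails}\label{s:light}

Here we prove Lemma~\ref{l:light}. Suppose that it fails, and let $S$ be a
random light-tailed member, drawn from the conditioned law $\nu$. This family
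has cost at most $3\delta^{-67}$.

By Lemma~\ref{l:reg}(i) and Lemma~\ref{l:weights}(ii), we have
$\int f_S\,d\pi\ge1-O(\delta^{-76}/D)$. Let $\phi\colon A\to[0,1]$ be a random
function. Applying Lemma~\ref{l:reg}(iv) to $\phi\pi$ and to $(1-\phi)\pi$, we
obtain the two-sided estimate
\begin{equation}\label{e:two}
 \E\Bigl|\int(f_S-1)\phi\,d\pi\Bigr|
 =O\bigl(\lambda\,I(S;\phi)+\delta^{-76}/D\bigr).
\end{equation}

\subsection{A noisy description}

Put
\[
 k:=\lceil\delta^{48}D\rceil,\qquad \rho^2:=8\delta^{-48},\qquad
 \sigma^2:=\delta^{-96}/D .
\]
Given $S$, let $\hat y$ be a Maurey average of $k$ samples, conditioned on
$|\hat y-y|\le\rho$. By \eqref{e:maurey}, its law is at most $2(8D)^k$ times a
law that does not depend on $S$. Let $\xi$ be an independent standard Gaussian
vector, and put
\[
 M:=(\hat y,\;y+\sigma\xi).
\]
Comparing the second coordinate with $\hat y+\sigma\xi$, we get
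\begin{equation}\label{e:info}
 I(S;M)\le\ln\bigl(2(8D)^k\bigr)+\frac{\rho^2}{2\sigma^2}=\tO(\delta^{48}D).
\end{equation}
The parameters are chosen so that
$\theta_0\lambda\cdot\tO(\delta^{48}D)=\tO(\sqrt\delta)=o(1)$.

Let $S'$ be a copy of $S$ that is conditionally independent of $S$ given $M$,
and let $y'$ and $u'$ belong to $S'$. Then $I(S;S')\le I(S;M)$. The vector
$v:=y-y'$ is symmetric, and $|v|\le2\rho$. Moreover $v=\sigma(\xi'-\xi)$, where
$\xi'$ is again standard Gaussian, although not independent of $\xi$. By the
Cauchy--Schwarz inequality,
\[
 \E e^{\ip{v,w}}\le e^{2\sigma^2|w|^2}\qquad\text{for all }w\in\R^D .
\]

\subsection{\boldmath The function $u$ is small on $S$}

We claim that
\begin{equation}\label{e:small}
 \E\int_S|u|\,d\pi=o(1).
\end{equation}
By \eqref{e:sep}, we have
$\int f_S|u|\,d\pi\le\int(f_S-1)u\,d\pi+o(1)$. Put $\bar y:=\E[y\mid M]$ and
$\bar u:=\ip{\bar y,z}$. Then $|y-\bar y|\le2\rho$, and
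\[
 \int(f_S-1)u\,d\pi=\ip{h_S,y-\bar y}+\int(f_S-1)\bar u\,d\pi,
 \qquad h_S:=\int(f_S-1)z\,d\pi .
\]

For the first term, let $\xi''$ be a standard Gaussian vector independent of
$S$. Then $\E|h_S|$ is a constant multiple of $\E|\ip{h_S,\xi''}|$. Truncate
the function $\ip{\xi'',z}$ at $\pm\sqrt D\ln D$; the expected error is at most
$D^{-10}$. Now apply \eqref{e:two} to its rescaled positive and negative parts,
which are independent of $S$. This gives
$\E|h_S|=\tO(\delta^{-76}/\sqrt D)$, and hence $\rho\,\E|h_S|=o(1)$.

For the second term, Jensen's inequality and the light tails give
\[
 \int|\bar u|\,d\pi\le1,\qquad \int(-\bar u-\theta_0)_+\,d\pi\le1/\ln D .
\]
Write $\bar u=(\bar u+\theta_0)_+-\theta_0-(-\bar u-\theta_0)_+$. The measure
$(\bar u+\theta_0)_+\pi/(2\theta_0)$ is determined by $M$. It has mass at most
$1$, and its density with respect to $\mu$ is at most $D^2$. By
Lemma~\ref{l:reg}(iv) and \eqref{e:info}, the first summand contributes at most
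$o(1)$ to $\E\int(f_S-1)\bar u\,d\pi$. The second contributes at most
$O(\theta_0\delta^{-76}/D)$, and the third at most $1/\ln D$. This proves
\eqref{e:small}.

\subsection{The two copies are close}

We now show that
\begin{equation}\label{e:close}
 \E\int\min\bigl(|u-u'|,\theta_0\bigr)\,d\pi=o(1).
\end{equation}
Note that $u-u'=\ip{v,z}$. Apply Lemma~\ref{l:clt} to $v$ and to $z=z(x)$,
where $x$ has law $\pi$ and is independent of everything so far. We take
$T:=\delta^{96}$ and $\tau:=\delta^{384}$. The conditional law of $x$ given
$(t,W)$ is
\[
 \pi_W\ \propto\ \exp\bigl(\ip{W,z}-t|z|^2/2\bigr)\,\pi .
\]
It is independent of $(S,S')$, and its average is $\pi$.

\emph{The set $S\cap S'$ is usually large in $\pi_W$.} We have
$d\pi_W/d\pi\le\exp(4\sqrt D\,|W|+2tD)$, and the expectation of this exponent
is $O(D\sqrt T)=O(\delta^{48}D)$. Put
\[
 b_1:=\int f_{S'}\,d\pi_W,\qquad b_2:=\int f_Sf_{S'}\,d\pi_W .
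\]
Apply Lemma~\ref{l:reg}(iv) to $S'$ and $\pi_W$, and then to $S$ and
$1_{S'}\pi_W$. It shows that $\E(b_1-1)_+$ and $\E(b_2-b_1)_+$ are both
$\tO(\delta^{95/2})$. On the other hand, conditional independence gives
\[
 \E b_2=\E\int\E[f_S\mid M]^2\,d\pi\ge\Bigl(\E\int f_S\,d\pi\Bigr)^2
 \ge1-O(\delta^{-76}/D).
\]
Hence $\E(1-b_2)_+=\tO(\delta^{95/2})$. So, except with probability
$\tO(\delta^{95/2})$,
\begin{equation}\label{e:both}
 \pi_W(S\cap S')=\gamma^2b_2\ge\frac1{2r^2}.
\end{equation}

\emph{The function $\ip{v,z}$ is usually Gaussian or nearly constant in
$\pi_W$.} For $|s|\le\ln D$ the condition $s^2\sigma\rho\le\tau$ holds. The two
terms in Lemma~\ref{l:clt} are $\tO(\delta^{48})$ and
$\tO(\delta^{-576}/\sqrt D)=\tO(\delta^{49})$. By Markov's inequality, except
with probability $\tO(\delta^{48})$,
\begin{equation}\label{e:flat}
 \int_{-\ln D}^{\ln D}|\psi''(s)-\psi''(0)|\,ds\le\ln^{-3}D .
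\end{equation}

Suppose that \eqref{e:both} and \eqref{e:flat} hold. Let $m_0$ and
$\varsigma^2=\psi''(0)$ be the mean and the variance of $Y:=\ip{v,z}$ under
$\pi_W$. We claim that
\begin{equation}\label{e:anti}
 \int|Y|\,d\pi_W\le|m_0|+\varsigma\le C_r\int_{S\cap S'}|Y|\,d\pi_W+o(1),
\end{equation}
where $C_r$ depends only on $r$. If $\varsigma<1/\ln D$, this follows from
$|m_0|\,\pi_W(S\cap S')\le\int_{S\cap S'}|Y|\,d\pi_W+\varsigma$.

If $\varsigma\ge1/\ln D$, then \eqref{e:flat} shows that the log-Laplace
transform of $(Y-m_0)/\varsigma$ is within $\ln^{-2}D$ of $s^2/2$ on $[-1,1]$.
Convergence of Laplace transforms on an interval around $0$ implies convergence
in distribution \cite{C}. Therefore the distribution function of
$(Y-m_0)/\varsigma$ is within $o(1)$ of the standard normal one, uniformly over
all cases under consideration. For a sufficiently small $c_r>0$ we thus have
\[
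 \pi_W\bigl\{|Y|\le c_r(|m_0|+\varsigma)\bigr\}\le\frac1{4r^2}.
\]
With \eqref{e:both}, this proves \eqref{e:anti}.

Now take expectations in \eqref{e:anti}, and use the trivial bound $\theta_0$
on the exceptional events. The left side of \eqref{e:close} is at most
\[
 2C_r\,\E\int_S|u|\,d\pi+o(1)+\theta_0\cdot\tO(\delta^{95/2}),
\]
which is $o(1)$ by \eqref{e:small}.

\subsection{The contradiction}

Put $\phi:=\min(u'_-,\theta_0)$. Since $S'$ is light-tailed,
$\int\phi\,d\pi\ge\frac12-1/\ln D$. By \eqref{e:two}, applied to
$\phi/\theta_0$, and by \eqref{e:info},
\[
 \E\int f_S\,\phi\,d\pi\ge\tfrac12-o(1).
\]
But $u>0$ on $S\cap A$, apart from a set of $\mu$-measure at most $D^{-20}$.
Wherever $u>0$, we have $\phi\le\min(|u-u'|,\theta_0)$. So the same expectation
is $o(1)$ by \eqref{e:close}. This contradiction proves Lemma~\ref{l:light}.
\qed

\section{Proof of the central limit lemma}\label{s:clt}

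Realize $W$ as $W_t$, where $W_a:=az+B_a$ for a standard Brownian motion
$(B_a)$ in $\R^D$. Given the path up to time $a$, the law of $z$ is its
original law reweighted by $\exp(\ip{w,z}-a|z|^2/2)$, with $w=W_a$. Let
$\Cov_a(w)$ be the covariance matrix of this reweighted law. Then
\[
 \psi''(s)=v^\T\Cov_t(W_t+sv)\,v .
\]
The time $t_0:=t-\tau$ is uniform in $[0,T]$. We first show that
\[
 \Delta:=\Cov_t(W_t)-\Cov_{t_0}(W_{t_0})
\]
is small, and then that the shift by $sv$ makes little difference.

\paragraph{The covariance moves slowly.}
The basic identity of stochastic localization \cite{E,EM} gives
\[
 \frac d{da}\,\E\tr\Cov_a(W_a)=-\E\|\Cov_a(W_a)\|^2 .
\]
The initial trace is at most $4D$. So
$\int_0^\infty\E\|\Cov_a(W_a)\|^2\,da\le4D$, and
\begin{equation}\label{e:frob}
 \E\|\Delta\|^2\le16D/T .
\end{equation}

For the trace norm, consider the unit vector
\[
 \chi:=\bigl(z,\sqrt D,\sqrt{4D-|z|^2}\bigr)\big/\sqrt{5D}\in\R^{D+2}
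\]
and the martingale $\varrho_a:=\E[\chi\chi^\T\mid W_a]$ of positive
semidefinite matrices of trace $1$. For such matrices the quantum Pinsker
inequality (see \cite{Wat}) states that
$\|\varrho-\varrho'\|_1^2\le2\tr\varrho(\ln\varrho-\ln\varrho')$. Put
$h(a):=-\E\tr\varrho_a\ln\varrho_a\in[0,\ln(D+2)]$. By the martingale property,
\[
 \E\|\varrho_t-\varrho_{t_0}\|_1^2\le
 \frac2T\int_0^T\bigl(h(a)-h(a+\tau)\bigr)\,da\le\frac{2\tau}T\ln(D+2).
\]
The conditional second moment of $z$ is a block of $5D\varrho_a$, and the
conditional mean is a block of $5\sqrt D\varrho_a$. The mean has length at most
$2\sqrt D$. Hence $\|\Delta\|_1\le25D\|\varrho_t-\varrho_{t_0}\|_1$, and
\begin{equation}\label{e:trace}
 \E\|\Delta\|_1=O\bigl(D\sqrt{\tau\ln D/T}\bigr).
\end{equation}

\paragraph{The shift is hard to detect.}
Condition on $t$, $z$, and $W_{t_0}$. Then
$W_t=W_{t_0}+\tau z+\sqrt\tau\,\xi_0$ for a standard Gaussian vector $\xi_0$.
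Let $P(\xi_0)$ be the matrix absolute value of $\Delta$, regarded as a function
of $\xi_0$. With $b:=sv/\sqrt\tau$ we have
\[
 \bigl|\psi''(s)-v^\T\Cov_{t_0}(W_{t_0})\,v\bigr|\le v^\T P(\xi_0+b)\,v .
\]
The density of $\xi_0+b$ with respect to $\xi_0$ is
$\Lambda_b:=\exp(\ip{\xi_0,b}-|b|^2/2)$. So the expectation of the right side
equals
\begin{equation}\label{e:split}
 \E\ip{P(\xi_0),\E\,vv^\T}+\E\ip{P(\xi_0),\Xi},\qquad
 \Xi:=\E_v\bigl[(\Lambda_b-1)\,vv^\T\bigr].
\end{equation}
The assumption on $v$ gives $\E\,vv^\T\preceq4\sigma^2\Id$. So the first term
is at most $4\sigma^2\E\|\Delta\|_1$.

For the second term, let $\tilde v$ be an independent copy of $v$, and put
$Y:=\ip{v,\tilde v}$ and $\alpha:=s^2/\tau$. We have
$\E_{\xi_0}(\Lambda_b-1)(\Lambda_{\tilde b})=e^{\ip{b,\tilde b}}-1$ and
$\E_{\xi_0}(\Lambda_b-1)=0$, and $Y$ is symmetric. Therefore
\[
 \E\|\Xi\|^2=\E\bigl[Y^2(e^{\alpha Y}-1)\bigr]
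 =\E\bigl[Y^2(\cosh\alpha Y-1)\bigr]
 \le\tfrac12\alpha^2\,\E\bigl[Y^4\cosh\alpha Y\bigr].
\]
Since $|\tilde v|\le2\rho$, we have $\E e^{aY}\le e^{8a^2\sigma^2\rho^2}$ for
all real $a$. As $\alpha\sigma\rho\le1$, it follows that
$\E\|\Xi\|^2=O(\alpha^2\sigma^4\rho^4)$. By the Cauchy--Schwarz inequality and
\eqref{e:frob}, the second term of \eqref{e:split} is
$O(\sqrt{D/T}\,\alpha\sigma^2\rho^2)$.

We apply the resulting bound for the given $s$ and for $s=0$. The triangle
inequality and \eqref{e:trace} then give Lemma~\ref{l:clt}, with absolute
constants throughout. \qed

\section{Conclusion}

For each fixed $r\ge50$ and large $d$, the bounds now read
\[
 \Omega(\sqrt d)\le\ln f(d,r)\le d^{1-c}.
\]
We conjecture that $\ln f(d,r)=d^{1/2+o(1)}$. A more careful choice of
parameters would increase $c$, but reaching the exponent $\frac12$ seems to
require a sharper form of Lemma~\ref{l:clt}.

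The other main question is whether, for fixed $d$ and $r\to\infty$, the
exponent of $r$ is $o(d)$. Our proof does not settle this. It uses that $r$ is
small in an essential way in \eqref{e:anti}, where a nearly Gaussian variable
cannot almost vanish on a set of measure $1/(2r^2)$. No such principle is
available for large $r$: for even $d$, a hyperplane through the origin with a
$\pm1$ normal already contains a fraction of order $d^{-1/2}$ of the points of
$\{-1,1\}^d$.

\end{document}
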